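\documentclass[letterpaper,12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\gh}{\mathfrak{g}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}

\title{Polynomial Decay of the Magnetization for the critical\\ Ising Model in three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
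\maketitle

\begin{abstract}
We prove that the magnetization of the Ising model on $\Z^3$ vanishes at a polynomial rate at the critical point. It is $O(h^{1/64})$ in a field $h$, it is $O((\beta-\beta_c)^{1/64})$ for $\beta>\beta_c$, and it is $O(L^{-1/64})$ at the center of a box of radius $L$ with plus boundary condition. As consequences we obtain polynomial spatial mixing at $\beta_c$ under arbitrary external fields, and polynomial local mixing of the critical random-cluster dynamics, uniformly in the volume. The proof integrates a bound on the susceptibility up to the critical point. That bound comes from comparing with zero-field correlations, together with an argument of Aizenman--Kesten--Newman type for random currents.
\end{abstract}

\section{Introduction}
Aizenman, Duminil-Copin and Sidoravicius~\cite{ADS} proved that the phase transition of the Ising model on $\Z^3$ is continuous. Write $M(\beta,h)$ for the magnetization of the plus state, and $\langle\cdot\rangle^+_{\Lambda_L,\beta}$ for the zero-field model on $\Lambda_L=[-L,L]^3\cap\Z^3$ with plus boundary condition. Their theorem says that
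\[
M(\beta_c,0)=\lim_{L\to\infty}\langle\sigma_0\rangle^+_{\Lambda_L,\beta_c}=0,
\]
and it comes with no rate. The magnetization is expected to follow power laws near the critical point, for instance $M(\beta_c,h)\approx h^{1/\delta}$ with $\delta\approx4.79$. To our knowledge no upper bound by any power has been proved in three dimensions, so that even $\delta<\infty$ was open. Here we prove such bounds.

\begin{thm}\label{main-thm}
There is a constant $C$ such that the nearest-neighbor Ising model on $\Z^3$ satisfies, for all $\beta,h\ge0$ and $L\ge1$,
\[
M(\beta,h)\le C\big((\beta-\beta_c)_++h\big)^{1/64}
\qquad\text{and}\qquad
\langle\sigma_0\rangle^+_{\Lambda_L,\beta_c}\le CL^{-1/64}.
\]
\end{thm}

The exponent $1/64$ is far from the predicted ones and we have not optimized it. The theorem has two consequences for mixing, the first in space and the second in time.

\begin{cor}\label{cor-space}
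Let $\beta\le\beta_c$ and consider the Ising model on $\Lambda_L$ with any external field $g:\Lambda_L\to[-\infty,\infty]$. Changing the boundary condition changes the expectation of $\sigma_0$ by at most $CL^{-1/64}$, where $C$ is an absolute constant.
\end{cor}

\begin{cor}\label{cor-time}
Let $\phi_N$ be the random-cluster measure on $(\Z/N\Z)^3$ with $q=2$ and $p=1-e^{-2\beta_c}$, and let $X_t$ be its heat-bath dynamics, with each edge updated at rate one. There is a constant $C$ such that for all $N\ge3$ and $t\ge1$, every edge $e$ and every initial state,
\[
\big|\PR(e\text{ is open in }X_t)-\phi_N(e\text{ is open})\big|\le Ct^{-1/200}.
\]
\end{cor}

In two dimensions, the exponents of the magnetization were found by Yang~\cite{Yang} and by Camia, Garban and Newman~\cite{CGN}. In 1986, Aizenman and Fern\'andez~\cite{AF} obtained the mean-field exponents for $d\ge4$, up to logarithms when $d=4$. Their differential inequalities rely on the bubble diagram and do not reach $d=3$. More recently, van Engelenburg, Garban, Panis and Severo~\cite{EGPS} showed that $\langle\sigma_0\rangle^+_{\Lambda_L,\beta_c}=L^{-1+o(1)}$ for $d\ge4$, and Hutchcroft~\cite{Hut} proved H\"older continuity of the magnetization on nonamenable groups. In the opposite direction, the lower bounds $M(\beta_c,h)\ge ch^{1/3}$ and $M(\beta,0)\ge c(\beta-\beta_c)^{1/2}$ near the critical point hold in every dimension~\cite{ABF}.

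Our plan resembles that of Prodromidis and Sly~\cite{PS}, who proved polynomial mixing of the Glauber dynamics at the tree uniqueness threshold. They reach the critical point by integrating the susceptibility, through the criterion of Bauerschmidt and Dagallier~\cite{BD}. To bound the susceptibility they expand along Weitz's tree of self-avoiding walks~\cite{Weitz}, and then pass to zero-field correlations by the inequality of Ding, Song and Sun~\cite{DSS}. We integrate along the field instead of the temperature. The role of the tree is played by a random current cluster, which expresses the susceptibility in a field through zero-field correlations on a random subgraph.

The easy bound on our susceptibility is $1/h$, whose integral diverges logarithmically. A logarithm is enough in~\cite{PS}, but here we must gain a power of $h$. To do so we use the fluctuation argument of Aizenman, Kesten and Newman~\cite{AKN}, first applied to random currents in~\cite{Hut}, and a gluing step modeled on Cerf's work on percolation~\cite{Cerf}. These are linked by a screening estimate, Proposition~\ref{prop-screen}. It shows that if the susceptibility were close to $1/h$, then deleting the cluster would leave much of its neighborhood magnetized.

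\section{Proof of the Main Theorem}
\subsection{Basic Definitions}
We first fix notation, list the known results that we use, and derive Theorem~\ref{main-thm} from a bound on the susceptibility. The letters $c,C$ stand for positive absolute constants, which may change from line to line.

\begin{defn}
\begin{itemize}
\item The Ising model on a finite graph $(V,E)$, with inverse temperature $\beta$ and field $g$, gives $\sigma\in\{-1,1\}^V$ probability proportional to
\[
\exp\Big(\beta\sum_{uv\in E}\sigma_u\sigma_v+\sum_{v\in V}g(v)\sigma_v\Big).
\]
Its expectation is $\langle\cdot\rangle_{V,g}$. We write $\sigma_B=\prod_{v\in B}\sigma_v$, and $\langle\sigma_x;\sigma_y\rangle$ for the covariance. Unless stated otherwise, $\beta=\beta_c$.
\item Let $\T=(\Z/N\Z)^3$. Subsets of $\T$ and of $\Z^3$ are viewed as induced subgraphs. For such a set $U$, let $G_U(x,y)=\langle\sigma_x\sigma_y\rangle_{U,0}$ if $x,y\in U$, and $G_U(x,y)=0$ otherwise.
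\item For a constant field $h>0$, the \textbf{magnetization} and \textbf{susceptibility} of the torus are
\[
m=m(h)=\langle\sigma_0\rangle_{\T,h},\qquad \chi=\chi(h)=m'(h)=\sum_{x\in\T}\langle\sigma_0;\sigma_x\rangle_{\T,h}.
\]
\item For $A\subset\T$, let $\partial A$ be the set of vertices outside $A$ with a neighbor in $A$. Let $m_A(v)=\langle\sigma_v\rangle_{\T\setminus A,h}$ for $v\notin A$, and $m_A(v)=0$ for $v\in A$.
\end{itemize}
\end{defn}

The following facts are classical; see \cite{GHS,LY} and the accounts in \cite{DC,FV}.

\begin{thm}\label{classical}
On a finite graph with nonnegative couplings and fields, the following hold.
\begin{enumerate}[(i)]
\item (Griffiths) $\langle\sigma_B\rangle$ is nonnegative and nondecreasing in every coupling and field, and $\langle\sigma_B\sigma_{B'}\rangle\ge\langle\sigma_B\rangle\langle\sigma_{B'}\rangle$.
\item (GHS) $\langle\sigma_x;\sigma_y\rangle$ is nonincreasing in every field. Equivalently,
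\[
\langle\sigma_z;\sigma_x\sigma_y\rangle\le\langle\sigma_x\rangle\langle\sigma_z;\sigma_y\rangle+\langle\sigma_y\rangle\langle\sigma_z;\sigma_x\rangle.
\]
\item (Lee--Yang) In a constant field $h$, the partition function is $Z(0)\prod_j(1+h^2/a_j^2)$ for some positive numbers $a_j$ with $\sum_ja_j^{-2}<\infty$.
\end{enumerate}
\end{thm}

By (ii), for all fields $g,g'\ge0$,
\begin{equation}\label{concave}
\langle\sigma_x\rangle_{V,g+g'}\le\langle\sigma_x\rangle_{V,g}+\sum_yg'(y)\langle\sigma_x;\sigma_y\rangle_{V,g}.
\end{equation}
Also, $m$ is concave on $[0,\infty)$ with $m(0)=0$. By (iii), $m(h)=|\T|^{-1}\sum_j2h/(h^2+a_j^2)$. The $j$-th term equals $(h+ia_j)^{-1}+(h-ia_j)^{-1}$, so its second derivative has modulus at most $4(h^2+a_j^2)^{-3/2}$, which is at most $2/h^2$ times the term itself. Thus
\begin{equation}\label{apriori}
\chi(h)\le\frac{m(h)}h,\qquad m(h/2)\ge\frac{m(h)}2,\qquad|\chi'(h)|\le\frac{2m(h)}{h^2}.
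\end{equation}

We need three facts about the critical point. The first is from~\cite{ADS}, the second is the infrared bound~\cite{FSS,MMS}, and the third follows from the Simon--Lieb inequality~\cite{Simon,Lieb}. All three are also proved in~\cite{DC}.

\begin{thm}\label{critical}
For the Ising model on $\Z^3$ at $\beta_c$ with zero field:
\begin{enumerate}[(i)]
\item $M(\beta_c,0)=0$, so the Gibbs measure is unique;
\item under this measure, $\langle\sigma_0\sigma_x\rangle\le C/(1+|x|)$ for all $x$;
\item $\sum_{a\in\Lambda_k\setminus\Lambda_{k-1}}G_{\Lambda_k}(0,a)\ge c$ for all $k\ge1$.
\end{enumerate}
\end{thm}

Recall that $M(\beta,\cdot)$ is right-continuous, and that the Gibbs measure is unique whenever $h>0$. When it is unique, the torus measures converge to it locally as $N\to\infty$; see~\cite{FV}. Our main estimate improves the first bound in \eqref{apriori} by a power of $h$.

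\begin{lem}\label{main-lem}
Let $\alpha=1/64$. There is $h_0>0$ such that for every $h\in(0,h_0]$ and all $N$ large enough, depending on $h$,
\[
\chi(h)\le h^{-1+\alpha}.
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{main-thm} given Lemma \ref{main-lem}]
Let $h\le h_0$. Since $\chi$ is nonincreasing, for large $N$ we have
\[
m(2h)-m(h)=\int_h^{2h}\chi(s)\,ds\le h^\alpha.
\]
Letting $N\to\infty$ gives $M(\beta_c,2h)-M(\beta_c,h)\le h^\alpha$. We apply this with $h/2,h/4,\dots$ in place of $h$ and add. By right-continuity and Theorem~\ref{critical}(i),
\begin{equation}\label{isotherm}
M(\beta_c,h)\le Ch^\alpha.
\end{equation}
As $M\le1$, this extends to all $h\ge0$ after enlarging $C$. By Griffiths' inequality, it also covers $\beta\le\beta_c$.

Now let $\beta$ vary on the torus. Summing the GHS inequality over the edges $xy$ gives $\partial_\beta m\le6m\,\partial_hm\le6\,\partial_hm$. So $s\mapsto m(\beta_c+t-s,h+6s)$ is nondecreasing on $[0,t]$. Letting $N\to\infty$, for $t,h>0$ we get
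\[
M(\beta_c+t,0)\le M(\beta_c+t,h)\le M(\beta_c,h+6t).
\]
Together with \eqref{isotherm}, this proves the first claim.

For the second claim, take $h=1/L$ and $N>2L+1$. For $1\le k\le L$, the plus boundary condition on $\Lambda_k$ acts as a field of at most $3\beta_c$ on $\Lambda_k\setminus\Lambda_{k-1}$. Griffiths' inequality and \eqref{concave} give
\[
\langle\sigma_0\rangle^+_{\Lambda_L,\beta_c}\le\langle\sigma_0\rangle^+_{\Lambda_k,\beta_c}\le m(h)+3\beta_c\sum_{y\in\Lambda_k\setminus\Lambda_{k-1}}\langle\sigma_0;\sigma_y\rangle_{\T,h}.
\]
Averaging over $k$ and using \eqref{apriori}, the left side is at most $m(h)+3\beta_c\chi(h)/L\le(1+3\beta_c)m(h)$. Let $N\to\infty$ and apply \eqref{isotherm}.
\end{proof}

\subsection{Proof of Lemma \ref{main-lem}}
We will write $\chi$ as the total mass of a measure on clusters $\cC\subset\T$. If $\chi$ is close to $1/h$, these clusters are large and sparse, and deleting one of them lowers the magnetization on a set that is not much larger than the cluster. Many boundary vertices of the cluster then remain magnetized, and this contradicts a square-root fluctuation bound. We begin with the random current representation~\cite{GHS,Aiz}.

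\begin{defn}
Let $U\subset\T$ and $h\ge0$. Join every vertex of $U$ to an extra vertex $\gh$. Put $J_e=\beta_c$ on lattice edges and $J_e=h$ on the new edges, which we call ghost edges.
\begin{itemize}
\item A \textbf{current} $\n$ assigns a nonnegative integer to every edge, and has weight $w(\n)=\prod_eJ_e^{\n_e}/\n_e!$. Its set of \textbf{sources} $\partial\n$ consists of the vertices of $U$ at which the sum of the incident values is odd. Let $Z_U(h)=\sum_{\partial\n=\emptyset}w(\n)$.
\item Let $Q_{U,h}^{B_1,B_2}$ be the measure that gives mass $w(\n_1)w(\n_2)/Z_U(h)^2$ to each pair of currents with $\partial\n_1=B_1$ and $\partial\n_2=B_2$. As source sets, $xy$ means $\{x\}\triangle\{y\}$ and $x\gh$ means $\{x\}$.
\item An edge is \textbf{open} if $\n_1+\n_2$ is positive on it. We write $x\con y$ if an open path joins $x$ and $y$.
\end{itemize}
\end{defn}

\begin{thm}[\cite{GHS,Aiz}]\label{switching}
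The quantity $2^{|U|}Z_U(h)$ is the Ising partition function of $U$, and $Q^{B_1,B_2}_{U,h}$ has total mass $\langle\sigma_{B_1}\rangle_{U,h}\langle\sigma_{B_2}\rangle_{U,h}$. If $x\in U$, $y\in U\cup\{\gh\}$ and the event $\cE$ depends only on $\n_1+\n_2$, then
\[
Q^{B_1,B_2}_{U,h}(\cE,\ x\con y)=Q^{B_1\triangle xy,\,B_2\triangle xy}_{U,h}(\cE,\ x\con y).
\]
\end{thm}

Three standard consequences are
\begin{align}
Q^{\emptyset,\emptyset}_{U,h}(v\con\gh)&=\langle\sigma_v\rangle_{U,h}^2,\label{sw1}\\
Q^{0x,\emptyset}_{\T,h}(0\ncon\gh)&=\langle\sigma_0;\sigma_x\rangle_{\T,h},\label{sw2}\\
Q^{xy,\emptyset}_{U,0}(u\con x)&=G_U(x,u)G_U(u,y).\label{sw3}
\end{align}
Define the measure
\[
\nu=\nu_h=\sum_{x\in\T}Q^{0x,\emptyset}_{\T,h}(\,\cdot\,,\ 0\ncon\gh),
\]
and write $\nu[F]$ for the integral of $F$. By \eqref{sw2}, $\nu$ has total mass $\chi$. Let $\cC$ be the open cluster of $0$. Under $\nu$, it touches no open ghost edge, so by parity it contains the other source $x$.

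On the event $\cC=A$, both currents vanish on the edges leaving $A$, including its ghost edges. On $\T\setminus A$ they are arbitrary sourceless currents. Summing over these, as in~\cite{AF}, we get
\begin{equation}\label{factor}
\nu_h(\cC=A)=W(A)\left(\frac{Z_{\T\setminus A}(h)}{Z_\T(h)}\right)^2,
\end{equation}
where $W(A)$ does not depend on $h$. Moreover, given $\cC=A$, the currents on $\T\setminus A$ have law $Q^{\emptyset,\emptyset}_{\T\setminus A,h}$.

The first proposition uses zero-field correlations to show that $\cC$ is large and sparse. Set $\kappa=\nu[|\cC|]$.

\begin{prop}\label{prop-size}
We have $\kappa\ge\chi^2$, and for every $v\in\T$,
\[
\nu\big[|\cC\cap(\cC+v)|\big]\le2\,G_\T(0,v)\,\kappa.
\]
\end{prop}

\begin{proof}
We first recall the proof of an inequality of Aizenman and Duminil-Copin~\cite[Appendix A]{ADC}: for $0,x,u,u'\in U$,
\begin{equation}\label{twopoints}
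Q^{0x,\emptyset}_{U,0}(u,u'\in\cC)\le G_U(0,u')G_U(u',u)G_U(u,x)+G_U(0,u)G_U(u,u')G_U(u',x).
\end{equation}
By Theorem~\ref{switching}, the left side equals $Q^{ux,0u}_{U,0}(u'\con u)$. Let $K$ be the cluster of $u'$ under the probability measure $Q^{\emptyset,\emptyset}_{U,0}$, and put
\[
a=G_{U\setminus K}(0,u),\quad \bar a=G_U(0,u),\quad b=G_{U\setminus K}(u,x),\quad\bar b=G_U(u,x).
\]
By Griffiths' inequality, $0\le a\le\bar a$ and $0\le b\le\bar b$. Summing over the cluster of $u'$ gives
\[
Q^{ux,0u}_{U,0}(u'\ncon u)=\E[ab],\qquad Q^{0u,\emptyset}_{U,0}(u'\ncon u)=\E[a],\qquad Q^{ux,\emptyset}_{U,0}(u'\ncon u)=\E[b].
\]
So the left side of \eqref{twopoints} is $\E[\bar a\bar b-ab]\le\bar b\,\E[\bar a-a]+\bar a\,\E[\bar b-b]$. By \eqref{sw3}, this last expression is the right side of \eqref{twopoints}.

From now on, let $U$ be the random set of vertices not connected to $\gh$ under $Q^{\emptyset,\emptyset}_{\T,h}$, and let $\E$ be the expectation over $U$. Its law is translation invariant. For any pair of currents, the set of vertices not connected to $\gh$ has no open edge leaving it, and the currents inside it are arbitrary zero-field currents. Under $\nu$, both sources lie in this set. Summing over its possible values gives
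\[
\nu[F(\cC)]=\E\sum_xQ^{0x,\emptyset}_{U,0}[F(\cC)],
\]
where a term is zero unless $0,x\in U$. Write $\chi_U(u)=\sum_xG_U(u,x)$. Taking $F=1$ gives $\chi=\E\chi_U(0)$. Translation invariance gives, for every $v$,
\begin{equation}\label{transport}
\sum_u\E[G_U(0,u)\chi_U(u+v)]=\sum_u\E[G_U(-u,0)\chi_U(v)]=\E[\chi_U(0)\chi_U(v)].
\end{equation}
By \eqref{sw3} and \eqref{transport} with $v=0$, we get $\kappa=\E[\chi_U(0)^2]\ge\chi^2$.

Finally, sum \eqref{twopoints} over $x$ and $u$ with $u'=u+v$, and use $G_U(u,u')\le G_\T(0,v)$. By \eqref{transport},
\[
\nu\big[|\cC\cap(\cC+v)|\big]\le G_\T(0,v)\big(\E[\chi_U(0)\chi_U(-v)]+\E[\chi_U(0)\chi_U(v)]\big).
\]
Each expectation on the right is at most $\kappa$ by the Cauchy--Schwarz inequality.
\end{proof}

For $A\subset\T$, define the set \textbf{screened} by $A$ to be
\[
\cS(A)=\{v\in\T:m_A(v)<m/2\}.
\]
It contains $A$.

\begin{prop}\label{prop-screen}
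For every $h>0$,
\[
\nu\big[|\cS(\cC)|\big]\le\frac2{h^2}\qquad\text{and}\qquad\nu\big[e^{hm|\cC|/2}\big]\le\frac2h.
\]
\end{prop}

\begin{proof}
Let $D_h(A)=\sum_{v\in\T}(m-m_A(v))$. Every term is nonnegative by Griffiths' inequality, so
\[
D_h(A)\ge m|A|\qquad\text{and}\qquad D_h(A)\ge\frac m2|\cS(A)|.
\]
Differentiating \eqref{factor} gives
\begin{equation}\label{derivative}
\frac{d}{dh}\nu_h(\cC=A)=-2D_h(A)\,\nu_h(\cC=A).
\end{equation}
Summing over $A$ and using \eqref{apriori}, we find $\nu[D_h(\cC)]=-\chi'(h)/2\le m/h^2$. This proves the first bound.

For $s\in[h/2,h]$ we have $D_s(A)\ge m(h/2)|A|\ge m(h)|A|/2$. Integrating \eqref{derivative} over this interval gives
\[
\nu_h(\cC=A)\,e^{hm(h)|A|/2}\le\nu_{h/2}(\cC=A).
\]
The right side sums to $\chi(h/2)\le2/h$.
\end{proof}

The next two propositions bound the quantity
\[
\Phi(A)=\sum_{a\in\partial A}m_A(a)^2
\]
from above and from below. The upper bound follows the method of \cite{AKN,Hut}.

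\begin{prop}\label{prop-akn}
For every integer $\ell\ge2$,
\[
\nu\big[\Phi(\cC)\one_{|\cC|\le\ell}\big]\le C(1+\chi)\sqrt{\ell\log\ell}.
\]
\end{prop}

\begin{proof}
Let $Y$ be the number of vertices of $\partial\cC$ that are connected to $\gh$. By \eqref{sw1} and the remark after \eqref{factor}, the left side equals $\nu[Y\one_{|\cC|\le\ell}]$.

Fix $x$ and normalize $Q^{0x,\emptyset}_{\T,h}$ to a probability measure. Condition on the parities of $\n_1$ and $\n_2$ on all lattice edges, and on their values on all ghost edges. Call a lattice edge \emph{free} if both currents are even on it. The other lattice edges are open. The free edges are open independently, each with probability $p=1-(\cosh\beta_c)^{-2}\in(0,1)$. Write $\PR_p$ for this product measure, and let
\[
\cE=\{0\ncon\gh,\ |\cC|\le\ell\}.
\]
This event is decreasing. On $\cE$, each vertex counted by $Y$ is joined to $\cC$ by a closed edge. That edge is free, and opening it destroys $\cE$. By Russo's formula,
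\begin{equation}\label{russo}
\E_p[Y\one_\cE]\le-\frac d{dp}\PR_p(\cE).
\end{equation}

On $\cE$, let $i$ and $j$ be the numbers of open and closed free edges with an endpoint in $\cC$, and put $X=(1-p)i-pj$. Note that $i+j\le6\ell$. The probability $\PR_p(\cE)$ is the sum of $p^i(1-p)^j$ over all possibilities for the cluster and the states of these edges. Hence
\begin{equation}\label{score}
\frac d{dp}\PR_p(\cE)=\frac{\E_p[X\one_\cE]}{p(1-p)}.
\end{equation}
Explore the cluster of $0$ by revealing the free edges that touch it one at a time, and stop after at most $6\ell$ steps. The sum of $\one_{\{e\text{ open}\}}-p$ over the revealed edges is a martingale with increments bounded by $1$. On $\cE$, its final value is $X$. With $t=\sqrt{48\ell\log\ell}$, Azuma's inequality gives
\[
\PR_p(\cE,\ |X|>t)\le2e^{-t^2/(12\ell)}=2\ell^{-4}.
\]
Since $|X|\le6\ell$ on $\cE$, it follows from \eqref{russo} and \eqref{score} that $\E_p[Y\one_\cE]\le C(t\,\PR_p(\cE)+\ell^{-3})$.

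We now average over the conditioning. The total mass of $Q^{0x,\emptyset}_{\T,h}$ is at most $1$, so by \eqref{sw2},
\[
Q^{0x,\emptyset}_{\T,h}[Y\one_\cE]\le C\big(t\,\langle\sigma_0;\sigma_x\rangle_{\T,h}+\ell^{-3}\big).
\]
On $\cE$ we have $x\in\cC$, so the left side vanishes unless $x$ is within distance $\ell$ of $0$. Summing over these at most $(2\ell+1)^3$ vertices proves the proposition.
\end{proof}

Let $e_1=(1,0,0)$ and fix an integer $r\ge1$. Call $u\in A$ \textbf{good} if $u+2ke_1\notin\cS(A)$ for some $1\le k\le r$, and \textbf{bad} otherwise. Write $A^{\rm good}$ and $A^{\rm bad}$ for the two sets. The lower bound on $\Phi$ is an Ising version of the gluing argument in~\cite{Cerf}.

\begin{prop}\label{prop-glue}
If $N>10r$, then every $A\subset\T$ satisfies
\[
\Phi(A)\ge c\,r^{-14}m^2\,|A^{\rm good}|.
\]
\end{prop}

\begin{proof}
Let $u$ be good, and choose $1\le k\le r$ with $y=u+2ke_1\notin\cS(A)$. In particular $y\notin A$. Let $B=(u+\Lambda_k)\cup(y+\Lambda_k)$, which is contained in $u+\Lambda_{3r}$.

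By Theorem~\ref{critical}(iii) and the symmetries of the cube, some vertex $z$ on the face shared by the two cubes has $G_{u+\Lambda_k}(u,z)\ge ck^{-2}$. Reflection in that face fixes $z$ and exchanges the cubes, so $G_{y+\Lambda_k}(z,y)\ge ck^{-2}$ as well. By Griffiths' inequality,
\[
G_B(u,y)\ge G_B(u,z)G_B(z,y)\ge cr^{-4}.
\]
Now $G_B(u,y)$ is the magnetization at $y$, in $B$, when $\sigma_u$ is fixed to $+1$. Fixing all spins of $A\cap B$ to $+1$ can only increase it. Doing so produces a field of at most $6\beta_c$ on $B\cap\partial A$, and none elsewhere on $B\setminus A$. By \eqref{concave} with $g=0$,
\[
cr^{-4}\le6\beta_c\sum_{a\in B\cap\partial A}G_{B\setminus A}(a,y).
\]
For each such $a$, Griffiths' inequality also gives
\[
m_A(a)\ge\langle\sigma_a\sigma_y\rangle_{\T\setminus A,h}\,m_A(y)\ge G_{B\setminus A}(a,y)\,\frac m2.
\]
Thus $\sum_{a\in B\cap\partial A}m_A(a)\ge cr^{-4}m$. As $|B|\le Cr^3$, the Cauchy--Schwarz inequality yields
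\[
\sum_{a\in(u+\Lambda_{3r})\cap\partial A}m_A(a)^2\ge c\,r^{-11}m^2.
\]
Sum over the good vertices $u$. Each $a$ is counted at most $(6r+1)^3$ times.
\end{proof}

\begin{proof}[Proof of Lemma \ref{main-lem}]
Let $h$ be small, and set
\[
\eta=h^\alpha,\qquad\lambda=\log(1/h),\qquad r=\lceil\lambda^2\eta^{-2}\rceil,\qquad\ell=\lceil\lambda^2/(h\eta)\rceil.
\]
By Theorem~\ref{critical}(i) and (ii), all large $N$ satisfy $N>10r$ and
\begin{equation}\label{line}
G_\T(0,je_1)\le\frac C{1+|j|}\qquad\text{for }|j|\le2r.
\end{equation}
Fix such an $N$ and suppose, for a contradiction, that $\chi>\eta/h$. By \eqref{apriori} and Proposition~\ref{prop-size},
\begin{equation}\label{hypothesis}
m\ge\eta,\qquad\chi\ge1,\qquad\kappa\ge\chi^2\ge\eta^2/h^2.
\end{equation}

We first show that few vertices are bad. For $v\in\T$, let $I(v)$ be the number of $k\in\{1,\dots,r\}$ with $v-2ke_1\in\cC$. Each bad vertex contributes $r$ to the sum of $I$ over $\cS(\cC)$, so
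\[
r\,|\cC^{\rm bad}|\le\sum_{v\in\cS(\cC)}I(v)\le|\cS(\cC)|^{1/2}\Big(\sum_{v\in\T}I(v)^2\Big)^{1/2}.
\]
By Proposition~\ref{prop-size} and \eqref{line},
\[
\nu\Big[\sum_vI(v)^2\Big]=\sum_{k,k'=1}^r\nu\big[|\cC\cap(\cC+2(k-k')e_1)|\big]\le C\kappa\,r\log r.
\]
We apply the Cauchy--Schwarz inequality under $\nu$, then Proposition~\ref{prop-screen}, and then \eqref{hypothesis}:
\[
\nu\big[|\cC^{\rm bad}|\big]\le\frac1r\Big(\frac2{h^2}\cdot C\kappa\,r\log r\Big)^{1/2}\le C\kappa\Big(\frac{\log r}{r\eta^2}\Big)^{1/2}\le\frac{C\kappa}{\sqrt\lambda}.
\]
For small $h$ this is at most $\kappa/4$.

Very large clusters also contribute little. By Proposition~\ref{prop-screen} and $m\ge\eta$, for small $h$,
\[
\nu\big[|\cC|\one_{|\cC|>\ell}\big]\le\frac2h\,\sup_{j\ge\ell}je^{-h\eta j/2}\le\frac{2\ell}h\,e^{-\lambda^2/2}\le\frac14\le\frac\kappa4.
\]
Therefore $\nu[|\cC^{\rm good}|\one_{|\cC|\le\ell}]\ge\kappa/2\ge\chi^2/2$. Propositions~\ref{prop-glue} and~\ref{prop-akn} now give
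\[
c\,r^{-14}\eta^2\chi^2\le\nu\big[\Phi(\cC)\one_{|\cC|\le\ell}\big]\le C\chi\sqrt{\ell\log\ell}.
\]
Divide by $\chi$, use $\chi>\eta/h$ and insert the values of $r$ and $\ell$. The result is
\[
\lambda^{-28}\eta^{31}h^{-1}\le C\lambda^{3/2}(h\eta)^{-1/2},\qquad\text{and so}\qquad\eta^{63/2}\le C\lambda^{30}h^{1/2}.
\]
Since $\eta=h^{1/64}$, this says that $h^{-1/128}\le C\log^{30}(1/h)$. That fails for all $h$ below an absolute constant $h_0$.
\end{proof}

\section{Proof of the Corollaries}
The first corollary uses the main theorem of Ding, Song and Sun, in the following form.

\begin{thm}[\cite{DSS}]\label{thm-dss}
For a ferromagnetic Ising model on a finite graph $V$, any fields $g:V\to[-\infty,\infty]$ and $b:V\to[0,\infty)$, and any vertex $o$,
\[
\langle\sigma_o\rangle_{V,g+b}-\langle\sigma_o\rangle_{V,g-b}\le\langle\sigma_o\rangle_{V,b}-\langle\sigma_o\rangle_{V,-b}.
\]
\end{thm}

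\begin{proof}[Proof of Corollary \ref{cor-space}]
By the FKG inequality, the extreme boundary conditions are all plus and all minus. They add the fields $b$ and $-b$, where $b(v)$ is $\beta$ times the number of neighbors of $v$ outside $\Lambda_L$. By Theorem~\ref{thm-dss}, the difference is at most $2\langle\sigma_0\rangle^+_{\Lambda_L,\beta}\le2\langle\sigma_0\rangle^+_{\Lambda_L,\beta_c}$, and Theorem~\ref{main-thm} applies.
\end{proof}

For the second corollary we use standard properties of the random-cluster model~\cite{Grimmett} and a mixing bound of Feng, Guo and Zhang.

\begin{thm}[{\cite[Theorem 4]{FGZ}}]\label{thm-fgz}
Let $p\in(0,1)$ and $q=2$. On a connected loopless multigraph $(V,E)$, the discrete-time heat-bath dynamics is within $\varepsilon$ of the random-cluster measure in total variation after $\lceil2|V||E|\log(2|E|/\varepsilon)\rceil$ steps, from any initial state.
\end{thm}

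\begin{proof}[Proof of Corollary \ref{cor-time}]
Theorem~\ref{thm-fgz} bounds the distance after $k$ steps by $2|E|e^{-k/(2|V||E|)}$. In continuous time the number of steps is Poisson with mean $|E|t$, so the distance at time $t$ is at most $2|E|e^{-t/(4|V|)}$. We may assume that $t$ is large. Put $L=\lfloor t^{1/3}/\log t\rfloor$. On graphs with $O(L^3)$ vertices and edges, the distance at time $t$ is then at most $C/t$. This settles the case $N\le2L+3$.

Otherwise, translate so that $0$ is an endpoint of $e$. Let $\Gamma$ be the graph formed by the edges with an endpoint in $\Lambda_L$. Let $\Gamma'$ be obtained from $\Gamma$ by merging the vertices outside $\Lambda_L$ into a single vertex $\gh$, and let $\phi^0,\phi^1$ be the random-cluster measures on $\Gamma,\Gamma'$. Under the monotone coupling, the restriction of $X_t$ to these edges lies above the dynamics on $\Gamma$ started from all edges closed, and below the dynamics on $\Gamma'$ started from all edges open. Hence both probabilities in the statement lie in the interval
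\[
\big[\phi^0(e\text{ is open})-C/t,\ \phi^1(e\text{ is open})+C/t\big].
\]
Under $\phi^1$, given the cluster of $\gh$, the configuration on the remaining vertices is a free random-cluster configuration on a subgraph of $\Gamma$. It is therefore dominated by $\phi^0$. Using the Edwards--Sokal coupling and Theorem~\ref{main-thm}, we conclude that
\[
\phi^1(e\text{ is open})-\phi^0(e\text{ is open})\le\phi^1(0\con\gh)=\langle\sigma_0\rangle^+_{\Lambda_L,\beta_c}\le CL^{-1/64}\le Ct^{-1/200}.\qedhere
\]
\end{proof}

\end{document}
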